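\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fp}{\mathfrak{p}}
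\newcommand{\ol}{\overline}
\numberwithin{equation}{section}

\title[Nonvanishing of anticyclotomic triple products]{Nonvanishing of anticyclotomic triple products via metaplectic Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f_1,f_2$ be fixed holomorphic newforms which do not have complex multiplication and are not twists of each other. Under a local condition at the nonsplit bad primes, we prove that the central value of the triple product of $f_1$, $f_2$, and a CM form of dominant weight is nonzero for all but finitely many members of an anticyclotomic family. Under the same assumptions, we deduce that the anticyclotomic diagonal cycle class of Alonso, Castella, and Rivero is not torsion. This is the analogue of Mazur's conjecture on Heegner points. The proof combines a crossing equation with Hida theory at infinitely many primes.
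\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $K=\Q(\delta)\subset\C$ be an imaginary quadratic field of discriminant $-D=\delta^2$, with class number $h_K$ and quadratic character $\eta$. Let $f_1,f_2$ be holomorphic newforms of weights $k_1,k_2\geq2$ and levels $N_1,N_2$. They generate unitary cuspidal representations $\pi_1,\pi_2$ of $\GL_2(\A)$, with central characters $\omega_1,\omega_2$. \textit{We assume throughout that neither form has complex multiplication, and that $f_2$ is not a twist of $f_1$.}

A unitary Hecke character $\chi$ of $K$ has \textit{type} $n$ if $\chi((\alpha))=(\alpha/|\alpha|)^n$ whenever $\alpha\equiv1$ modulo the conductor. For $n\geq1$, its automorphic induction $\pi_\chi$ is generated by a CM newform of weight $n+1$. Call $\chi$ \textit{self-dual} if $\eta\cdot\chi|_{\A^\times}=\omega_1\omega_2$, and \textit{admissible} if in addition $n+1\geq k_1+k_2$. For admissible $\chi$, put
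\[
L(\chi)=L(\tfrac12,\pi_1\otimes\pi_2\otimes\widetilde{\pi}_\chi).
\]
This is the central value of a self-dual $L$-function of degree $8$. We study its vanishing as $\chi$ varies, with $f_1,f_2$ held fixed. We impose the following condition on an ideal $\ff$ of $K$.
\begin{itemize}
\item[(H)] For every prime $\ell\mid DN_1N_2\Nm\ff$ which does not split in $K$, there is an $i\in\{1,2\}$ such that $\ell\nmid N_i$ and the Fourier coefficient $a_\ell(f_i)$ is nonzero.
\end{itemize}
If the conductor of $\chi$ satisfies (H), then all local root numbers are $+1$, and $L(\chi)$ is expected to be nonzero with few exceptions. We confirm this.

\begin{thm}[Generic nonvanishing]\label{thm:main}
Let $\ff$ satisfy \textup{(H)}, and let $p\nmid6h_K$ be a prime which splits in $K$. Then $L(\chi)\neq0$ for all but finitely many admissible $\chi$ of conductor dividing $\ff p^\infty$.
\end{thm}

Both the weight and the power of $p$ in the conductor may vary. The forms $f_1,f_2$ need not be ordinary or unramified at $p$.

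The analytic input is a much weaker statement. For a finite set $S$ of places of $\Q$, let $\X_S$ be the group of unitary Hecke characters of $K$ which are trivial on $\A^\times$, trivial on $K_\ell^\times$ for every nonsplit prime $\ell$, and unramified at the primes in $S$.

\begin{prop}[One nonvanishing twist]\label{prop:one}
Let $\chi$ be admissible, with conductor $\ff$ satisfying \textup{(H)}. Let $S$ contain $\infty$ and the primes dividing $6h_KDN_1N_2\Nm\ff$. Then $L(\chi\lambda)\neq0$ for some $\lambda\in\X_S$ of type $0$.
\end{prop}

\begin{rem}[Twists]\label{rem:twists}
Some assumption relating $f_1$ and $f_2$ is needed. If $\pi_2=\widetilde{\pi}_1$, then $L(\chi)$ has the factor $L(\frac12,\chi^{-1})$, which vanishes whenever $\chi$ has root number $-1$.
\end{rem}

\begin{rem}[Limitations]\label{rem:H}
Condition (H) asks nothing at split primes, and the primes with $a_\ell(f_1)=0$ have density zero \cite{Se}. For example, (H) holds if $f_1,f_2$ are weight $2$ newforms for $\Gamma_0(11)$ and $\Gamma_0(37)$, $D=7$, and $\ff=(\delta)$. It is nevertheless stronger than asking for the local root numbers to be $+1$, and we do not treat the remaining cases. Our proof also gives no bound for the number of exceptional $\chi$.
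\end{rem}

Theorem~\ref{thm:main} has a consequence for algebraic cycles. Mazur conjectured, and Cornut and Vatsal proved \cite{Co,CV}, that Heegner points are nontrivial in the anticyclotomic $\Z_p$-extension of $K$. Alonso, Castella, and Rivero \cite{ACR} constructed an anticyclotomic Euler system for $f_1\otimes f_2$ in which diagonal cycles take the place of Heegner points. Their divisibility in the Iwasawa main conjecture assumes that this system is nontrivial, and they ask whether the methods of Cornut and Vatsal can prove it \cite[remark after Theorem~D]{ACR}. Corollary~\ref{cor:cycles} establishes the nontriviality under our assumptions, by a different method.

The table lists the earlier generic nonvanishing theorems closest to ours. Degrees are over $\Q$.

\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Citation}&\textbf{Object twisted}&\textbf{Degree}&\textbf{Varying parameter}\\
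\hline\hline
\cite{Ro}&Hecke character&2&Conductor\\
\hline
\cite{Gr}&Hecke character&2&Weight\\
\hline
\cite{Va,Co,CV}&One newform&4&Conductor\\
\hline
\cite{Hs14}&One newform (CM form dominant)&4&Conductor\\
\hline
\textbf{This paper}&\textbf{Two newforms}&$\mathbf{8}$&\textbf{Weight and conductor}\\
\hline
\end{tabular}
\end{center}

We prove Proposition~\ref{prop:one} by expanding an integral of four automorphic forms in two ways. Identities of this kind, known as crossing equations or spectral reciprocity formulas, were used for subconvexity by Bernstein and Reznikov \cite{BR} and by Michel and Venkatesh \cite{MV}. Versions in which two of the factors are unary theta functions appear in work of Bir\'o \cite{Bi} and Nelson \cite{Ne}. We evaluate the continuous spectrum by Shimura's integral for the symmetric square \cite{Sh}, and we separate it from the discrete spectrum by an argument familiar from the comparison of trace formulas \cite{La}. The use of $p$-adic interpolation to reduce to finitely many exceptions follows Greenberg \cite{Gr}.

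\subsection{Organization}
Section~\ref{sec:cycles} gives the application to diagonal cycles. Section~\ref{sec:crossing} derives the crossing equation, and Section~\ref{sec:strategy} explains informally how we use it. Section~\ref{sec:main} deduces Theorem~\ref{thm:main} from Proposition~\ref{prop:one} and a $p$-adic statement, Proposition~\ref{prop:padic}. The former is proved in Sections~\ref{sec:local} and~\ref{sec:isolate}, and the latter in Section~\ref{sec:padic}.

\subsection{Notation}
Write $G=\GL_2$, with center $Z$ and upper unipotent subgroup $\N=\{n(b)\}$. Put $d(a)=\diag(a,1)$ and $t(a)=\diag(a,a^{-1})$, and let $[\SL_2]=\SL_2(\Q)\backslash\SL_2(\A)$. The standard maximal compact subgroup of $\SL_2(\A)$ is $\mathbf{K}=\prod_v\mathbf{K}_v$. Whittaker functions are taken with respect to the standard character $\mathbf{e}$ of $\A/\Q$. We write $K_v=K\otimes\Q_v$, and $O_\ell$ for the maximal order of $K_\ell$. The symbol $\doteq$ denotes equality up to a nonzero constant coming from Haar measures.

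The $\pi_i$ are tempered at every place, by Deligne's theorem. Hence a local Whittaker function satisfies $W(d(a)k)=O_\varepsilon(|a|^{1/2-\varepsilon})$ as $a\to0$, for $k$ in a compact set. It decays rapidly as $a\to\infty$.

\section{Application to diagonal cycles}\label{sec:cycles}

\textit{In this section only, we place ourselves in the setting of} \cite[Theorem~D]{ACR}. Thus $k_1\equiv k_2\pmod 2$, and $\psi$ is an algebraic Hecke character of $K$ of conductor $\ff$. Its theta series has even weight $k$, level $N_\psi$, and nebentypus inverse to that of $f_1f_2$. The prime $p\nmid 2h_KN_1N_2\Nm\ff$ splits in $K$. The forms $f_1,f_2$ are ordinary at $p$, non-Eisenstein, and $p$-distinguished. The integer $\gcd(N_\psi,N_1,N_2)$ is squarefree, and the finite local root numbers are $+1$.

Let $\mathbf{f}$ be the CM Hida family attached to $\psi$. Its coefficient ring is identified with the anticyclotomic Iwasawa algebra $\Lambda_{\mathrm{ac}}$. Let $\mathscr{L}_p=\mathscr{L}_p(\mathbf{f},f_1,f_2)$ be Hsieh's $p$-adic $L$-function, and let $\boldsymbol{\kappa}_\infty$ be the Iwasawa cohomology class of \cite{ACR}, formed with the same test vectors. Let $X$ be the dual Selmer group denoted there by $X_{\mathcal F}(\mathbb{A}^\dagger_{\mathbf{f}f_1f_2})$.

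\begin{thm}[Known results]\label{thm:known}\leavevmode
\begin{enumerate}
\item \cite{Hs21} At the specialization of $\mathbf{f}$ of level prime to $p$ and weight $k'\geq k_1+k_2$, where $k'\equiv k\pmod{2(p-1)}$, the value of $\mathscr{L}_p^2$ is a nonzero multiple of the central triple product $L$-value.
\item \cite{BSV,DR22,ACR} A $\Lambda_{\mathrm{ac}}$-linear regulator map, with values in the fraction field of $\Lambda_{\mathrm{ac}}$, sends $\boldsymbol{\kappa}_\infty$ to a nonzero multiple of $\mathscr{L}_p$.
\item \cite[Theorem~D]{ACR} Suppose that the big image hypothesis of \cite{ACR} holds and that $\boldsymbol{\kappa}_\infty$ is not $\Lambda_{\mathrm{ac}}$-torsion. Then $X$ is torsion, and its characteristic ideal contains $\mathscr{L}_p^2$ after inverting $p$.
\end{enumerate}
\end{thm}

\begin{cor}[Nontriviality of diagonal cycles]\label{cor:cycles}
Assume \textup{(H)} and $p\geq5$. Then $\mathscr{L}_p\neq0$, and $\boldsymbol{\kappa}_\infty$ is not $\Lambda_{\mathrm{ac}}$-torsion. If the big image hypothesis holds, then $X$ is torsion and its characteristic ideal contains $\mathscr{L}_p^2$ after inverting $p$.
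\end{cor}

\begin{proof}
The $L$-values in (1) are the numbers $L(\chi)$ for infinitely many admissible $\chi$ of conductor $\ol{\ff}$. By Theorem~\ref{thm:main}, one of them is nonzero. So $\mathscr{L}_p\neq0$, and the other assertions follow from (2) and (3).
\end{proof}

\section{The crossing equation}\label{sec:crossing}

We detect the vanishing of $L(\chi)$ through periods.

\begin{thm}[Harris--Kudla \cite{HK91,HK04}, Prasad \cite{Pr}]\label{thm:HK}
Let $\chi$ be admissible of type $n=k_1+k_2+2m-1$, with conductor satisfying \textup{(H)}. The following are equivalent.
\begin{enumerate}
\item $L(\chi)\neq0$.
\item The integral $\int_{Z(\A)G(\Q)\backslash G(\A)}\varphi_1\varphi_2\ol{\varphi_3}$ is nonzero for some $\varphi_1\in\pi_1$, $\varphi_2\in\pi_2$, $\varphi_3\in\pi_\chi$.
\item The $\pi_\chi$-component of $\Hol(\partial^mg_1\cdot g_2)$ is nonzero for some holomorphic $g_1\in\pi_1$, $g_2\in\pi_2$.
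\end{enumerate}
Here $\partial$ is the Maass--Shimura operator and $\Hol$ is holomorphic projection.
\end{thm}

In general the theorem involves a quaternion algebra. Here the algebra is split, because the weights are unbalanced and (H) makes one of the three representations a principal series at each prime.

\subsection{The four-fold integral}
Put $m_1=1$ and $m_2=D$. Let $r_i$ be the Weil representation of the metaplectic group $\Mp_2(\A)$ on $\mathcal{S}(\A)$ attached to the form $m_iu^2$; see \cite{Ge}. If $\tilde t(a)$ is a lift of $t(a)$, then
\[
r_i(n(b))\Phi(u)=\mathbf{e}(m_ibu^2)\Phi(u),\qquad r_i(\tilde t(a))\Phi(u)=\gamma_i(\tilde t(a))|a|^{1/2}\Phi(au).
\]
The $\gamma_i$ are genuine unitary characters, trivial on rational points, and $\gamma_1\gamma_2=\eta$. Since $\Nm(u_1+u_2\delta)=u_1^2+Du_2^2$, the product $r=r_1\otimes r_2$ is the Weil representation of $\SL_2(\A)$ on $\mathcal{S}(\A_K)$. It extends to the group of pairs $(x,\tau)\in G(\A)\times\A_K^\times$ with $\det x=\Nm\tau$, by
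\begin{equation}\label{eq:similitude}
r(d(\Nm\tau),\tau)\Phi(\xi)=|\Nm\tau|^{1/2}\Phi(\tau\xi).
\end{equation}

Let $V=\pi_1\otimes\pi_2\otimes\ol{\mathcal{S}(\A_K)}=\bigotimes_v'V_v$, where the local components of the $\pi_i$ are realized in their Whittaker models. Define an $\SL_2(\A)$-invariant functional on $V$ by
\[
Q(\varphi_1\otimes\varphi_2\otimes\ol\Phi)=\int_{[\SL_2]}\varphi_1(x)\varphi_2(x)\sum_{\xi\in K}\ol{r(x)\Phi(\xi)}\,dx.
\]
When $\Phi=\Phi_1\otimes\Phi_2$, the sum over $\xi$ factors, and
\begin{equation}\label{eq:crossing}
Q(\varphi_1\otimes\varphi_2\otimes\ol\Phi)=\int_{[\SL_2]}(\varphi_1\varphi_2)\,(\ol{\theta_1\theta_2})=\int_{[\SL_2]}(\varphi_1\ol{\theta_1})\,(\varphi_2\ol{\theta_2}),
\end{equation}
where $\theta_i(x)=\sum_{u\in\Q}r_i(x)\Phi_i(u)$. This is our crossing equation. We expand each of its two sides in turn.

\subsection{Expansion over Hecke characters}
Let $\tau\in\A_K^\times$ act on $V$ through the pair $(d(\Nm\tau),\tau)$. For $w\in V$, the function $\tau\mapsto Q(\tau w)$ is $K^\times$-invariant. An element $z\in\A^\times$ acts on $V$ as $\omega_1\omega_2\eta(z)\,t(z)$. Hence for self-dual $\chi$, the function $Q(\tau w)\ol{\chi(\tau)}$ descends to the compact group
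\[
\mathcal{C}=\A_K^\times/K^\times\A^\times.
\]

\begin{lem}\label{lem:first}
Let $\chi$ be as in Theorem~\ref{thm:HK}. If $L(\chi)=0$, then $\int_{\mathcal{C}}Q(\tau w)\ol{\chi(\tau)}\,d\tau=0$ for all $w\in V$.
\end{lem}

\begin{proof}
Let $K^1$ be the norm one torus. For $x\in G(\A)$ with $\det x=\Nm\tau$, set
\[
\theta_{\Phi,\chi}(x)=\int_{K^1(\Q)\backslash K^1(\A)}\sum_{\xi\in K}r(x,\tau\tau_1)\Phi(\xi)\,\chi(\tau\tau_1)\,d\tau_1.
\]
Extend this by left $G(\Q)$-invariance, and then by zero, to $G(\A)$. The result lies in $\pi_\chi$; this is the theta construction of CM forms \cite{JL,HK91}. For $w=\varphi_1\otimes\varphi_2\otimes\ol\Phi$, integrating first over $K^1$ gives
\[
\int_{\mathcal{C}}Q(\tau w)\ol{\chi(\tau)}\,d\tau\doteq\int_{Z(\A)G(\Q)\backslash G(\A)}\varphi_1\varphi_2\ol{\theta_{\Phi,\chi}}.
\]
The right side vanishes by Theorem~\ref{thm:HK}.
\end{proof}

\subsection{Expansion over the metaplectic spectrum}
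\textit{From now on, our vectors in $V_\infty$ are built from $\SO(2)$-finite Whittaker functions and polynomial multiples of $e^{-2\pi\Nm\xi}$.} This class is preserved by the unit circle in $K_\infty^\times$. Each $w$ is then a finite sum of tensors to which \eqref{eq:crossing} applies.

For such a tensor, put $F_i=\varphi_i\ol{\theta_i}$. These are genuine, $\mathbf{K}$-finite, rapidly decreasing functions on $\SL_2(\Q)\backslash\Mp_2(\A)$. By the spectral theorem \cite{Ge,MW}, the genuine $L^2$-space is the sum of a discrete part and a continuous part. The first is a Hilbert sum of irreducibles. The second is the direct integral of the principal series $I(\gamma_1\mu)$, over unitary Hecke characters $\mu$ of $\Q$ modulo inversion. Accordingly,
\begin{equation}\label{eq:plancherel}
\int_{[\SL_2]}F_1F_2=\int_{[\SL_2]}F_1^{\mathrm{disc}}F_2^{\mathrm{disc}}+\int\E_w(\mu)\,d\mu
\end{equation}
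for a suitable Haar measure $d\mu$, where
\[
\E_w(\mu)=\sum_\phi\int_{[\SL_2]}F_1E(\phi)\int_{[\SL_2]}F_2\ol{E(\phi)}.
\]
Here $\phi$ runs over a $\mathbf{K}$-finite orthonormal basis of $I(\gamma_1\mu)$, and $E(\phi)$ is its Eisenstein series. The density $\E_w$ is continuous and integrable, and $\E_w(\mu^{-1})=\E_w(\mu)$. We extend it to general $w$ by linearity.

To compute it, define an $\SL_2(\Q_v)$-invariant functional on $V_v$, for each $y\in\Q_v^\times$, by
\begin{equation}\label{eq:R}
R_v(y;W_1\otimes W_2\otimes\ol\Phi)=\int_{\N(\Q_v)\backslash\SL_2(\Q_v)}W_1(x)\,W_2(d(Dy^2)x)\,\ol{r(x)\Phi(1+y\delta)}\,dx.
\end{equation}
For a unitary character $\mu_v$ of $\Q_v^\times$, let
\begin{equation}\label{eq:B}
B_v(\mu_v;w_v)=\int_{\Q_v^\times}R_v(y;w_v)\,(\eta_v\mu_v^{-1}\omega_{2,v}^{-1})(y)\,|y|^{-1/2}\,d^\times y.
\end{equation}
Write $\Pi_i=\Ad\pi_i$. This is a self-dual cuspidal representation of $\GL_3(\A)$, because $f_i$ does not have complex multiplication \cite{GJ}.

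\begin{prop}[Density of the continuous spectrum]\label{prop:density}
The integrals \eqref{eq:R} and \eqref{eq:B} converge absolutely, and $R_v$ is continuous in $y$. Let $S'$ be a finite set of places containing $\infty$ and the primes dividing $2DN_1N_2$. Suppose that $w=\bigotimes w_v$ is the standard spherical vector outside $S'$, and that $\mu$ is unramified outside $S'$. Then
\[
\E_w(\mu)\doteq\frac{L^{S'}(\frac12,\Pi_1\otimes\mu)\,L^{S'}(\frac12,\Pi_2\otimes\eta\mu^{-1})}{L^{S'}(1,\mu^2)\,L^{S'}(1,\mu^{-2})}\prod_{v\in S'}B_v(\mu_v;w_v).
\]
\end{prop}

\begin{proof}
By linearity, assume that $\varphi_i$ and $\Phi_i$ are factorizable. Let $W_i$ be the Whittaker function of $\varphi_i$. The constant term of $F_i$ is $\sum_{u\in\Q^\times}J_i(u,x)$, where
\[
J_i(a,x)=W_i(d(m_ia^2)x)\,\ol{r_i(x)\Phi_i(a)}.
\]
Since $t(a)=a^{-1}d(a^2)$, we have
\[
J_i(u,\tilde t(a)x)=\ol{\gamma_i}(\tilde t(a))\,\omega_i^{-1}(a)\,|a|^{1/2}J_i(ua,x).
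\]
Unfold the Eisenstein series in their region of convergence, and then continue analytically. Using $\gamma_1\gamma_2=\eta$, we obtain
\[
\E_w(\mu)\doteq\int_{\mathbf{K}}Z_1(\mu,k)\,Z_2(\eta\mu^{-1},k)\,dk,\qquad
Z_i(\mu,x)=\int_{\A^\times}J_i(a,x)\,(\mu\omega_i^{-1})(a)\,|a|^{-1/2}\,d^\times a.
\]
Each $Z_i$ is a product of local integrals $Z_{i,v}$.

Let $\ell\notin S'$, and let $\alpha,\beta$ be the Satake parameters of $\pi_{i,\ell}$. Write $W_{i,\ell}(d(\ell^j))=\ell^{-j/2}b_i(\ell^j)$. The Hecke relations give
\begin{equation}\label{eq:squares}
\sum_{j\geq0}b_i(\ell^{2j})\,\omega_{i,\ell}(\ell)^{-j}X^j=\frac{1-X^2}{(1-X)(1-\alpha\beta^{-1}X)(1-\beta\alpha^{-1}X)}.
\end{equation}
Taking $X=\mu_\ell(\ell)\ell^{-1/2}$ shows that $Z_{i,\ell}(\mu_\ell,1)=L_\ell(\frac12,\Pi_i\otimes\mu)/L_\ell(1,\mu^2)$.

At any place, temperedness makes $Z_{i,v}$ absolutely convergent for unitary $\mu_v$, and also after twisting by $|\cdot|^s$ with $\operatorname{Re}s>-\frac12$. Write $Z_{1,v}Z_{2,v}$ as an integral over $(a_1,a_2)$ and substitute $a_1=a$, $a_2=ay$. We have $r(t(a))\Phi(\xi)=\eta_v(a)|a|\Phi(a\xi)$, and $dx=|a|^{-2}d^\times a\,dk$ for $x=t(a)k$. Therefore
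\begin{equation}\label{eq:BZ}
\int_{\mathbf{K}_v}Z_{1,v}(\mu_v,k)\,Z_{2,v}(\eta_v\mu_v^{-1},k)\,dk\doteq B_v(\mu_v;w_v).
\end{equation}
The same bounds give absolute convergence and continuity.
\end{proof}

The proof also shows that $B_v(\mu_v|\cdot|^s;w_v)$ is holomorphic for $|\operatorname{Re}s|<\frac12$.

\section{Strategy and heuristics}\label{sec:strategy}

Nothing in this section is needed for the proofs.

There are about $q$ ring class characters of conductor $q$, and the corresponding $L$-functions have conductor about $q^8$. A first moment is therefore far out of reach. Instead, suppose that all the twists in Proposition~\ref{prop:one} vanish. Then $Q$ vanishes on a space of vectors which is unconstrained at almost every split prime. Hecke operators at those primes can be applied to one bracket on the right side of \eqref{eq:crossing}, and this forces the continuous spectrum to contribute zero on its own. By Proposition~\ref{prop:density}, that is an identity between $L$-functions along the whole critical line, which we can refute by looking at Dirichlet coefficients.

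Split primes cannot distinguish $\mu$ from $\eta\mu$, so the identity has two terms. We show that they can cancel only if $\Pi_1\cong\Pi_2$. This matches the exception in Remark~\ref{rem:twists}.

The twist found in this way may be ramified at many split primes, and we must move it into the given $\Z_p$-family. Every embedding $\ol\Q\to\ol\Q_p$, for any split $p$, provides a $p$-adic family through a given character. Any two of these families share infinitely many points, so generic nonvanishing passes from one to the other. Together they reach all of $\X_S$. They do not change values on ramified primes, which is why Proposition~\ref{prop:one} has to control those values. The classes of ramified primes play a similar exceptional role in \cite{Co,Va,CV}, where the rest of the torsion is handled with Ratner's theorems.

\section{Proof of generic nonvanishing assuming results below}\label{sec:main}

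Let $p\nmid6h_K$ be split, let $\iota\colon\ol\Q\to\ol\Q_p$ be an embedding, and let $\fp$ be the prime of $K$ which it induces. Put $\Gamma=1+p\Z_p$, with projection $\langle\cdot\rangle\colon\Z_p^\times\to\Gamma$. For a fractional ideal $\fa$ prime to $\fp$, write $\fa^{h_K}=(\alpha)$ and set $\langle\fa\rangle=\langle\iota\alpha\rangle^{1/h_K}\in\Gamma$.

A character $\kappa\colon\Gamma\to\ol\Q_p^\times$ is \textit{arithmetic of weight} $j\in\Z$ if $\rho_\kappa(u)=\kappa(\langle u\rangle)u^{-j}$ is a character of $\Z_p^\times$ of finite order. For such $\kappa$, define
\[
\lambda_\kappa(\fa)=\iota^{-1}\kappa\big(\langle\fa\rangle/\langle\ol\fa\rangle\big)\qquad\text{for }\fa\text{ prime to }p.
\]
On principal ideals, $\lambda_\kappa((\alpha))=(\alpha/\ol\alpha)^j\rho_\kappa(\alpha/\ol\alpha)$, where we suppress $\iota$. So $\lambda_\kappa$ is a unitary Hecke character of type $2j$, unramified outside $p$. It is trivial on $\A^\times$ and on $K_\ell^\times$ for all nonsplit $\ell$. Let $\Y_\iota$ be the group of all the $\lambda_\kappa$.

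\begin{prop}[Nonvanishing in a $p$-adic family]\label{prop:padic}
Let $\chi$ be admissible, with conductor satisfying \textup{(H)}. If $L(\chi)\neq0$, then $L(\chi')\neq0$ for all but finitely many admissible $\chi'\in\chi\Y_\iota$.
\end{prop}

We prove this in Section~\ref{sec:padic}.

\begin{lem}[The $p$-adic families generate]\label{lem:generate}
Suppose $S$ contains the primes dividing $6h_K$. Then $\X_S$ is generated by the groups $\Y_\iota$, where $p$ runs over split primes outside $S$ and $\iota$ over all embeddings $\ol\Q\to\ol\Q_p$.
\end{lem}

\begin{proof}
Each such $\Y_\iota$ lies in $\X_S$. Let $\lambda\in\X_S$. Every finite order character of $\Z_p^\times$ is of the form $\rho_\kappa$. Also, a character trivial on $\A^\times$ is unramified at $\ol\fp$ once it is unramified at $\fp$. After multiplying $\lambda$ by finitely many $\lambda_\kappa$, we may therefore assume that it is unramified everywhere.

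Let $\lambda_\iota\in\Y_\iota$ be the unramified character attached to $\kappa(u)=u^{p-1}$. By Pontryagin duality, it suffices to show that $\lambda(\tau)=1$ for every $\tau\in\mathcal{C}$ killed by all the $\lambda_\iota$. Represent $\tau$ by an idele with associated ideal $\fa$ and archimedean component $z$, and put $\beta=z/\ol z$. An unramified character $\lambda'$ of $\mathcal{C}$ of type $2j$ takes the value $\lambda'(\fa)\beta^{-j}$ on $\tau$. Hence $\beta^{p-1}=\lambda_\iota(\fa)$. In particular $\beta$ is algebraic, and for $p$ prime to $\fa$,
\[
\iota(\beta)^{p-1}=\big(\langle\fa\rangle/\langle\ol\fa\rangle\big)^{p-1}.
\]
Since $\Q_p$ contains the $(p-1)$st roots of unity, $\iota(\beta)\in\Q_p$. This holds for every $\iota$, so almost every prime which splits in $K$ splits completely in $K(\beta)$. By Chebotarev's theorem, $\beta\in K$.

By Hilbert's Theorem~90, we can change the idele by an element of $K^\times$ so that $\beta=1$. Then $\lambda_\iota(\fa)=1$. Writing $\fa^{h_K}=(\alpha)$, we get $(\alpha/\ol\alpha)^{p-1}=1$, and so $\fa=\ol\fa$. Thus $\fa$ is a product of ramified primes and an ideal generated by a rational number. Hence $\lambda(\tau)=\lambda(\fa)=1$.
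\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider self-dual characters whose conductors satisfy (H). Call such a character $\chi$ \textit{$\iota$-good} if $\chi\Y_\iota$ contains an admissible character with nonzero $L$-value.

We claim that this does not depend on $\iota$ or on its residue characteristic. Let $\iota,\iota'$ lie over split primes $p',p''\nmid6h_K$. Define
\[
\lambda_*(\fa)=(\alpha/\ol\alpha)^{(p'-1)(p''-1)},\qquad\text{where }\fa^{h_K}=(\alpha).
\]
This character has positive type and belongs to $\Y_\iota\cap\Y_{\iota'}$. If $\chi$ is $\iota$-good, then by Proposition~\ref{prop:padic}, $\chi\lambda_*^j$ is admissible with $L(\chi\lambda_*^j)\neq0$ for all large $j$. So $\chi$ is $\iota'$-good, as claimed. We may now speak simply of good characters. Goodness is preserved under multiplication by each $\Y_\iota$.

Let $\chi$ be admissible of conductor dividing $\ff p^\infty$. Its conductor satisfies (H), because $p$ splits. Choose $S$ as in Proposition~\ref{prop:one}. Then $\chi\lambda$ is good for some $\lambda\in\X_S$, so $\chi$ is good by Lemma~\ref{lem:generate}.

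Finally, fix $\iota$ over $p$. The pairs $(j,\rho_\kappa)$ form a subgroup of finite index among all pairs consisting of an integer and a finite order character of $\Z_p^\times$. Hence the self-dual characters of conductor dividing $\ff p^\infty$ fall into finitely many cosets of $\Y_\iota$. Each coset is good, so by Proposition~\ref{prop:padic} it contains only finitely many admissible characters with vanishing $L$-value.
\end{proof}

\section{Choice of local test vectors}\label{sec:local}

\textit{In this section and the next, $\chi$ and $S$ are as in Proposition~\ref{prop:one}.} Define compact sets $C_v\subset K_v^\times$ by
\[
C_v=\begin{cases}
\text{the unit circle}&\text{if }v=\infty,\\
O_\ell^\times\cup\varpi O_\ell^\times&\text{if }v=\ell\text{ is ramified, with uniformizer }\varpi,\\
O_\ell^\times&\text{if }v=\ell\text{ is inert, or split and in }S,\\
\{1\}&\text{if }v=\ell\text{ is split and not in }S.
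\end{cases}
\]
Give each $C_v$ its natural probability measure. The image of $\prod_vC_v$ in $\mathcal{C}$ is a closed subgroup $\mathcal{C}_S$, and the product measure maps to its Haar measure. The characters of $\mathcal{C}/\mathcal{C}_S$ are exactly the elements of $\X_S$ of type $0$. For $w_v\in V_v$, put
\[
w_v^\natural=\int_{C_v}\ol{\chi_v(\tau)}\,\tau w_v\,d\tau.
\]
For $v\notin S$ this fixes the spherical vector, so it defines an operator $w\mapsto w^\natural$ on $V$.

\begin{prop}[Local nonvanishing]\label{prop:local}
For each $v\in S$, there exist $w_v\in V_v$ and a unitary character $\mu_v$ with $B_v(\mu_v;w_v^\natural)\neq0$.
\end{prop}

By \eqref{eq:B} and Fourier uniqueness, it is enough to find $w_v$ and $y$ with $R_v(y;w_v^\natural)\neq0$. At most finite places this will follow from the next lemma.

\begin{lem}\label{lem:trilinear}
Let $\sigma_1,\sigma_2,\sigma_3$ be irreducible tempered representations of $G(\Q_\ell)$ whose central characters have trivial product. Suppose that $\sigma_2$ is induced from unitary characters $\nu,\nu'$, and that $\nu/\nu'$ does not have order exactly $2$. Then every square class of $\Q_\ell^\times$ contains arbitrarily small $b$ for which the trilinear form
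\[
T_b(W_1,W_2,W_3)=\int_{Z\N\backslash G(\Q_\ell)}W_1(x)\,W_2(d(b)x)\,W_3(d(-1-b)x)\,dx
\]
on the Whittaker models is nonzero.
\end{lem}

\begin{proof}
Choose $c\in\Q_\ell^\times$ with $|c|\neq1$, such that $\nu(c^2)\neq\nu'(c^2)$ if $\nu\neq\nu'$. The hypothesis on $\nu/\nu'$ allows this. Put $u(a,x)=|a|^{-1/2}W_2(d(a)x)$. For small $|a|$, this is a combination of $\nu(a)$ and $\nu'(a)$, or of $\nu(a)$ and $\nu(a)\log|a|$ if $\nu=\nu'$. All such combinations occur as $W_2$ varies \cite[\S3]{JL}. Thus
\begin{equation}\label{eq:asymp}
u(c^2a,x)-\nu'(c^2)u(a,x)=\nu(a)\phi(x)\qquad\text{for small }|a|,
\end{equation}
where $W_2\mapsto\phi$ is a nonzero intertwining map to the representation induced from $(\nu,\nu')$. That representation is irreducible, so the map is onto.

For fixed vectors and small $b$, smoothness lets us replace $d(-1-b)$ by $d(-1)$ in $T_b$. Write $x=d(a)k$ with $k\in G(\Z_\ell)$, so that $dx=|a|^{-1}d^\times a\,dk$. The left side of \eqref{eq:asymp} is bounded on $\Q_\ell^\times\times G(\Z_\ell)$. Dominated convergence therefore gives, as $b\to0$,
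\[
|c^2b|^{-1/2}T_{c^2b}-\nu'(c^2)|b|^{-1/2}T_b=\nu(b)\int_{Z\N\backslash G(\Q_\ell)}W_1(x)W_3(d(-1)x)\phi(x)\,dx+o(1).
\]
The last integral can be made nonzero. Indeed, take $W_1(d(a))$ and $W_3(d(-a))$ to be the indicator function of a small neighborhood of $1$, and take $\phi$ supported close to the Borel subgroup. With this choice, one of $T_b$ and $T_{c^2b}$ is nonzero for every sufficiently small $b$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
\textit{The archimedean place.} Let $\chi$ have type $n$. Take $\Phi(\xi)$ to be $\xi^ne^{-2\pi\Nm\xi}$ or $\ol\xi{}^{\,n}e^{-2\pi\Nm\xi}$, whichever gives $w_\infty^\natural=w_\infty$. It has weight $n+1$. Let $W_2$ be the lowest weight vector. Let $W_1$ be the vector of weight $n+1-k_2$, which exists by admissibility. For $a>0$ we have $W_2(d(a))=a^{k_2/2}e^{-2\pi a}$ and $W_1(d(a))=a^{k_1/2}P(a)e^{-2\pi a}$, with $P$ a nonzero polynomial. The integrand in \eqref{eq:R} is $\SO(2)$-invariant. So $R_\infty(y;w_\infty)$ is a nowhere vanishing function of $y$ times
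\[
\int_0^\infty a^{(k_1+k_2+n-1)/2}P(a)\,e^{-4\pi(1+Dy^2)a}\,d^\times a.
\]
This Laplace transform does not vanish identically.

\textit{A reduction at finite places.} Let $v=\ell$, and suppose that $R_\ell(y;w_\ell^\natural)=0$ for all $y$ and $w_\ell$. Let $\chi'$ be any unitary character of $K_\ell^\times$ which agrees with $\chi_\ell$ on $\Q_\ell^\times C_\ell$. By \cite[\S\S3--4]{JL}, the functions
\[
W_\Phi(x)=\int_{\Nm\tau=\det x}r(x,\tau)\Phi(1)\,\chi'(\tau)\,d\tau
\]
lie in the Whittaker model of $\pi_{\chi'}$, and their translates span it. (The integral is zero if $\det x$ is not a norm.) Suppose that $1+Dy^2\neq0$, and apply \eqref{eq:similitude} with $1+y\delta$ in place of $\tau$. This shows that
\[
\int_{K_\ell^\times/\Q_\ell^\times}R_\ell\big(y;\tau(W_1\otimes W_2\otimes\ol\Phi)\big)\,\ol{\chi'(\tau)}\,d\tau
\]
is a nonzero multiple of
\begin{equation}\label{eq:T}
\int_{Z\N\backslash G(\Q_\ell)}W_1(x)\,W_2(d(Dy^2)x)\,\ol{W_\Phi(d(1+Dy^2)x)}\,dx.
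\end{equation}
The double integral converges absolutely, even for split $\ell$, because the integral defining $W_\Phi(d(a)k)$ is $O_\varepsilon(|a|^{1/2-\varepsilon})$ after inserting absolute values. It vanishes by our supposition, as one sees by integrating first over $C_\ell$. Since \eqref{eq:T} is a $G(\Q_\ell)$-invariant trilinear form, it vanishes on the full Whittaker models.

Now $x\mapsto\ol{W_\Phi(d(-1)x)}$ is a Whittaker function for $\widetilde{\pi}_{\chi'}$. So, after permuting the factors and translating $x$ on the left, \eqref{eq:T} is one of the forms $T_b$. Here $b$ is a ratio of two of the numbers $1$, $Dy^2$, $-1-Dy^2$.

\textit{Split primes.} In this case $\pi_{\chi'}$ is a principal series. We may twist its two characters by $|\cdot|^{it}$ and $|\cdot|^{-it}$, so we can arrange that their ratio does not have order $2$. As $-D$ is a square, $b=-1-Dy^2$ takes every sufficiently small nonzero value. The vanishing of \eqref{eq:T} then contradicts Lemma~\ref{lem:trilinear}, with $\sigma_2=\widetilde{\pi}_{\chi'}$.

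\textit{Nonsplit primes with $\ell\nmid N_i$ and $a_\ell(f_i)\neq0$ for some $i$.} Here $\pi_{i,\ell}$ is unramified, and the ratio of its Satake parameters is not $-1$. Lemma~\ref{lem:trilinear} again gives a contradiction. We take $\sigma_2=\pi_{i,\ell}$, with $b=Dy^2$ if $i=2$ and $b=(Dy^2)^{-1}$ if $i=1$.

\textit{The remaining primes.} By (H), $\ell$ is inert, $\pi_1,\pi_2,\chi$ are unramified at $\ell$, and $a_\ell(f_2)=0$. Take the spherical vector $w_\ell=w_\ell^\natural$, with $\Phi$ the indicator function of $O_\ell$. Take $y=\ell$, so that $1+y\delta$ is a unit. Since $b_2(\ell^{2j})=(-\omega_{2,\ell}(\ell))^j$, the integral \eqref{eq:R} is a nonzero multiple of
\[
\sum_{j\geq0}b_1(\ell^{2j})\,\omega_{1,\ell}(\ell)^{-j}\ell^{-j}.
\]
This is nonzero by \eqref{eq:squares}.
\end{proof}

Where no averaging takes place, we can even prescribe the character.

\begin{lem}\label{lem:free}
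For any prime $q\notin S$ and unitary character $\mu_q$ of $\Q_q^\times$, there is a vector $w_q\in V_q$ with $B_q(\mu_q;w_q)\neq0$.
\end{lem}

\begin{proof}
The two factors in \eqref{eq:BZ} define intertwining maps into a dual pair of unitary principal series of $\Mp_2(\Q_q)$, and \eqref{eq:BZ} is the duality pairing. The maps are nonzero, since $a\mapsto J_{i,q}(a,1)$ can be any function in $C_c^\infty(\Q_q^\times)$. Genuine unitary principal series of $\Mp_2(\Q_q)$ are irreducible \cite{Ge,Wa}, so both maps are onto.
\end{proof}

\section{Isolating the continuous spectrum}\label{sec:isolate}

We now prove Proposition~\ref{prop:one}. \textit{Assume for contradiction that $L(\chi\lambda)=0$ for all $\lambda\in\X_S$ of type $0$.}

For $w\in V$, the function $Q(\tau w^\natural)\ol{\chi(\tau)}$ is the average of $Q(\tau w)\ol{\chi(\tau)}$ over $\mathcal{C}_S$. It is continuous on $\mathcal{C}/\mathcal{C}_S$, and all its Fourier coefficients vanish by Lemma~\ref{lem:first}. Hence
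\begin{equation}\label{eq:vanish}
Q(w^\natural)=0\qquad\text{for all }w\in V.
\end{equation}

\begin{lem}\label{lem:two}
Let $S'\supseteq S$ be finite, and let $w$ be spherical outside $S'$. Then
\[
\E_{w^\natural}(\mu)+\E_{w^\natural}(\eta\mu)=0
\]
for every unitary Hecke character $\mu$ unramified outside $S'$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of split primes outside $S'$. For $\ell\in\Sigma$, let $\mathcal{T}_\ell$ be the element of the genuine spherical Hecke algebra of $\Mp_2(\Q_\ell)$ which acts on $I(\gamma_1\mu)$ by $\mu_\ell(\ell)+\mu_\ell(\ell)^{-1}$. The $\mathcal{T}_\ell$ are commuting bounded self-adjoint operators on the genuine $L^2$ functions which are spherical at $\Sigma$.

By \eqref{eq:crossing}, $Q(w^\natural)$ is a finite sum $\sum_j\int F_{1,j}F_{2,j}$. The spectral theorem gives a finite complex measure $\mathbf{m}$ on a product of compact intervals indexed by $\Sigma$, such that
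\[
\int P\,d\mathbf{m}=\sum_j\int_{[\SL_2]}F_{1,j}\cdot P(\mathcal{T})F_{2,j}
\]
for every polynomial $P$. The operator $P(\mathcal{T})$ is a finite combination of translations at primes in $\Sigma$. These send $\varphi_2\ol{\theta_2}$ to products of the same kind, and $\natural$ does nothing at those primes. So the right side equals $Q((w')^\natural)$ for some $w'\in V$, and it vanishes by \eqref{eq:vanish}. By the Stone--Weierstrass theorem, $\mathbf{m}=0$.

The discrete spectrum contributes a purely atomic measure to $\mathbf{m}$. By \eqref{eq:plancherel}, the continuous spectrum contributes the image of $\E_{w^\natural}(\mu)\,d\mu$ under
\[
\mu\longmapsto\big(\mu_\ell(\ell)+\mu_\ell(\ell)^{-1}\big)_{\ell\in\Sigma}.
\]
If $\mu$ and $\mu'$ have the same image, then $(1+\eta)(\mu+\mu^{-1})$ and $(1+\eta)(\mu'+\mu'^{-1})$ agree at almost all primes. Distinct Hecke characters are linearly independent on any cofinite set of primes. So the fibers of this map are the sets $\{\mu^{\pm1},\eta\mu^{\pm1}\}$. In particular, the image measure has no atoms, and it must vanish by itself. It follows that the sum of $\E_{w^\natural}$ over almost every fiber is zero. Since $\E_{w^\natural}$ is continuous and invariant under inversion, the lemma follows.
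\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:one}]
For $v\in S$, fix $w_v$ as in Proposition~\ref{prop:local}, and abbreviate $B_v(\cdot)=B_v(\cdot\,;w_v^\natural)$. Fix a split prime $q_0\notin S$. Choose a finite order Hecke character $\mu$, unramified outside $S\cup\{q_0\}$, which agrees with the character from Proposition~\ref{prop:local} on the maximal compact subgroup of $\Q_v^\times$ for each $v\in S$. The prime $q_0$ is there only to correct the parity. Then $s\mapsto B_v(\mu_v|\cdot|^s)$ is holomorphic near the imaginary axis and not identically zero.

Let $\ell_0\notin S$ be any inert prime. Choose a prime $q\neq q_0$ which is a nonresidue modulo $\ell_0$ and satisfies $q\equiv1\pmod{8D\prod_{\ell\in S}\ell}$. Then $q$ splits in $K$. The quadratic character $\xi$ of $\Q(\sqrt q)$ is trivial at every place in $S$, and $\xi(\ell_0)=-1$. Put $S'=S\cup\{q_0,q\}$.

Let $\nu$ be either $\mu$ or $\mu\xi$. By Lemma~\ref{lem:free}, choose $w_v$ for $v=q_0,q$ so that $B_v(\nu_v;w_v)\neq0$. Take spherical vectors outside $S'$. Apply Lemma~\ref{lem:two} to $\nu|\cdot|^s$ with $s$ imaginary, and insert Proposition~\ref{prop:density}. The denominators in the two terms are equal. So are the factors at $q_0$ and $q$, where $\eta$ is trivial. Thus, for imaginary $s$ outside a discrete set,
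\[
\frac{L^{S'}(\frac12+s,\Pi_1\otimes\nu)\,L^{S'}(\frac12-s,\Pi_2\otimes\eta\nu^{-1})}{L^{S'}(\frac12+s,\Pi_1\otimes\eta\nu)\,L^{S'}(\frac12-s,\Pi_2\otimes\nu^{-1})}=-\prod_{v\in S}\frac{B_v(\eta_v\mu_v|\cdot|^s)}{B_v(\mu_v|\cdot|^s)}.
\]
The right side is the same for both choices of $\nu$.

Apply the functional equation to the two $L$-functions of $\Pi_2$. This introduces a quotient of local $\gamma$-factors at the places of $S'$. The factors at $q_0$ and $q$ cancel, and those in $S$ do not depend on the choice of $\nu$. We conclude that the meromorphic function
\[
\frac{L^{S'}(s,\Pi_1\otimes\nu)\,L^{S'}(s,\Pi_2\otimes\eta\nu)}{L^{S'}(s,\Pi_1\otimes\eta\nu)\,L^{S'}(s,\Pi_2\otimes\nu)}
\]
is the same for $\nu=\mu$ and $\nu=\mu\xi$. Let $A_i(\ell)$ be the trace of the Satake parameter of $\Pi_i$ at $\ell$. The coefficient of $\ell_0^{-s}$ in this Dirichlet series is $2\nu(\ell_0)(A_1(\ell_0)-A_2(\ell_0))$, and it changes sign when $\mu$ is replaced by $\mu\xi$. Hence $A_1(\ell_0)=A_2(\ell_0)$.

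This holds for every inert $\ell_0\notin S$. Taking logarithms of Euler products and using temperedness, we find that as $s\to1^+$,
\[
0=\sum_{\ell\notin S}\frac{(1-\eta(\ell))(A_1(\ell)-A_2(\ell))A_1(\ell)}{\ell^s}
=\log\frac{L^S(s,\Pi_1\times\Pi_1)\,L^S(s,\Pi_1\times\Pi_2\otimes\eta)}{L^S(s,\Pi_1\times\Pi_2)\,L^S(s,\Pi_1\times\Pi_1\otimes\eta)}+O(1).
\]
Since $f_2$ is not a twist of $f_1$, we have $\Pi_1\not\cong\Pi_2$ \cite[Theorem~4.1.2]{Ra}. Also $\Pi_1\not\cong\Pi_i\otimes\eta$, because the central characters differ. By \cite{JS,Sha}, the function $L^S(s,\Pi_1\times\Pi_1)$ has a pole at $s=1$, while the other three are finite and nonzero there. The right side therefore tends to infinity, which is a contradiction.
\end{proof}

\section{Interpolation in a \texorpdfstring{$p$}{p}-adic family}\label{sec:padic}

It remains to prove Proposition~\ref{prop:padic}. We follow the usual construction of triple product $p$-adic $L$-functions \cite{Hi88,DR14,Hs21}. We need no exact interpolation formula, and this lets us allow arbitrary ramification.

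Algebraic numbers are viewed in $\ol\Q_p$ through $\iota$. On $q$-expansions, let $\Theta=q\,d/dq$, let $U$ and $\mathsf{V}$ be the usual operators at $p$, and let $e=\lim U^{n!}$. We use Hida's identity \cite{Hi88}
\begin{equation}\label{eq:hol}
e\Hol(\partial^mg_1\cdot g_2)=e(\Theta^mg_1\cdot g_2).
\end{equation}

Twisting $\pi_1$ and $\pi_\chi$ by the same Dirichlet character changes neither the $L$-values nor the periods. The same is true of twisting $\pi_1$ and $\pi_2$ by inverse characters. So Theorem~\ref{thm:HK} remains available after such twists. By a twist of the first kind, \textit{assume that $\chi$ is unramified at $\ol\fp$}.

Let $\chi$ have type $n=k_1+k_2+2m-1$. Put $\psi(\fa)=\chi(\fa)(\Nm\fa)^{n/2}$, taken to be $0$ unless $\fa$ is prime to the conductor, and
\[
\vartheta=\sum_{\fp\nmid\fa}\psi(\fa)q^{\Nm\fa}\in\pi_\chi.
\]
Its $U$-eigenvalue $\alpha=\psi(\ol\fp)$ is a $p$-adic unit of complex absolute value $p^{n/2}$. Let $N_\chi$ be the prime-to-$p$ part of the conductor of $\pi_\chi$. In tame level $N$, the ordinary forms in $\pi_\chi$ have as a basis the $\vartheta(q^c)$ with $c\mid N/N_\chi$.

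\begin{lem}[Test vectors]\label{lem:test}
Suppose $L(\chi)\neq0$. After a twist of the second kind, there are classical forms $g_i\in\pi_i$ on some $\Gamma_1(Np^r)$, with $p\nmid N$ and with algebraic integer coefficients, such that $Ug_1=0$ and $e(\Theta^mg_1\cdot g_2)$ has nonzero $\pi_\chi$-component.
\end{lem}

\begin{proof}
The map in Theorem~\ref{thm:HK}(3) is a nonzero $G(\A_{\mathrm{fin}})$-equivariant map to the irreducible space of holomorphic vectors in $\pi_\chi$. So $\vartheta$ is the image of a finite sum of tensors $g_1\otimes g_2$. Translate by $d(M^{-1})\in G(\A_{\mathrm{fin}})$, with $M$ sufficiently divisible. Then all the $g_i$ become $\N(\widehat\Z)$-invariant, and $\vartheta$ becomes a multiple of $\vartheta(q^M)$. Next average over $d(\widehat\Z^\times)$, which fixes $\vartheta(q^M)$. We may then assume that in each tensor, $g_1$ and $g_2$ transform under this group by inverse characters. Twisting by the corresponding Dirichlet characters makes them classical forms for some $\Gamma_1$, without changing their product.

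Since $e(\vartheta(q^M))\neq0$, the image of one of these tensors has nonzero ordinary projection. Fix the twist belonging to that tensor. Let $\mathcal{M}_i$ be the space of forms in $\pi_i$ on $\Gamma_1(Np^r)$ with algebraic coefficients, for a large enough level with $r\geq1$. Let $\mathcal{B}(u_1,u_2)$ denote the $\pi_\chi$-component of $e(u_1u_2)$. By \eqref{eq:hol}, $\mathcal{B}$ is nonzero on $\Theta^m\mathcal{M}_1\times\mathcal{M}_2$.

From $U(\mathsf{V}u_1\cdot u_2)=u_1\cdot Uu_2$, we get
\begin{equation}\label{eq:deplete}
\mathcal{B}((1-\mathsf{V}U)u_1,u_2)=\mathcal{B}(u_1,u_2)-\alpha^{-1}\mathcal{B}(Uu_1,Uu_2).
\end{equation}
By Deligne's bound, the eigenvalues of $U\otimes U$ on $\Theta^m\mathcal{M}_1\otimes\mathcal{M}_2$ have complex absolute value at most $p^{m+(k_1+k_2-2)/2}=p^{(n-1)/2}$. None of them equals $\alpha$, so $1-\alpha^{-1}U\otimes U$ is invertible. Hence \eqref{eq:deplete} is nonzero for some $u_1=\Theta^mg$ and $u_2=g_2$. Take $g_1=(1-\mathsf{V}U)g$ and clear denominators.
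\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:padic}]
Let $g_1,g_2$ be as in Lemma~\ref{lem:test}. Let $\Lambda=\mathcal{O}[[\Gamma]]$, where $\mathcal{O}$ is the ring of integers in a large enough finite extension of $\Q_p$, and write $[u]\in\Lambda$ for the element given by $u\in\Gamma$. Define
\[
\boldsymbol\vartheta=\sum_{\fp\nmid\fa}\psi(\fa)[\langle\fa\rangle]^2q^{\Nm\fa},\qquad
\boldsymbol\Psi=e\Big(g_2\cdot\sum_{p\nmid c}c^ma_c(g_1)[\langle c\rangle]q^c\Big).
\]
Let $\kappa$ be arithmetic of weight $j$. Then $\chi\lambda_\kappa$ is admissible exactly when $j\geq-m$, which we now assume. For $\fa$ prime to $p$,
\[
\kappa(\langle\fa\rangle)^2=\lambda_\kappa(\fa)\,\rho_\kappa(\Nm\fa)\,(\Nm\fa)^j.
\]
So the specialization $\boldsymbol\vartheta_\kappa$ is an ordinary form in $\pi_{\chi\lambda_\kappa}\otimes\rho_\kappa$. By \eqref{eq:hol},
\begin{equation}\label{eq:special}
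\boldsymbol\Psi_\kappa=e\Hol\big(\partial^{m+j}(g_1\otimes\rho_\kappa)\cdot g_2\big).
\end{equation}
Both forms have weight $n+1+2j$, and their nebentypus is that of $\vartheta$ times $\rho_\kappa^2$.

Let $\mathbf{S}$ be the module of ordinary $\Lambda$-adic cusp forms of tame level $N$ with these weights and characters. It contains $\boldsymbol\vartheta$ and $\boldsymbol\Psi$. Our parametrization differs from the usual one by an automorphism of $\Lambda$, because $p$ is odd. Hida's control theorem \cite{Hi86} says that $\mathbf{S}$ is free of finite rank, and that $\mathbf{S}\otimes_\kappa\ol\Q_p$ is the full space of classical ordinary cusp forms of tame level $N$ with the given weight and character.

Choose an $\mathcal{O}$-linear combination $T$ of Hecke operators away from $Np$ which, at $\kappa=1$, separates $\pi_\chi$ from the other systems of eigenvalues. Write $T\boldsymbol\vartheta=\mathbf{a}\boldsymbol\vartheta$, and let $\nu$ be the number of divisors of $N/N_\chi$. The forms $\boldsymbol\vartheta(q^c)$ with $c\mid N/N_\chi$ are independent. So the characteristic polynomial of $T$ on $\mathbf{S}$ factors as $(X-\mathbf{a})^\nu P(X)$, with $P\in\Lambda[X]$. By the choice of $T$, the element $P(\mathbf{a})$ is nonzero at $\kappa=1$.

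The operator $T$ is semisimple on each classical space. Therefore, whenever $P(\mathbf{a})$ is nonzero at $\kappa$, the operator $P(T)$ specializes to a nonzero multiple of the projection onto the span of the $\boldsymbol\vartheta_\kappa(q^c)$. By Lemma~\ref{lem:test}, it follows that $P(T)\boldsymbol\Psi$ is nonzero at $\kappa=1$.

A nonzero element of $\Lambda$ has finitely many zeros. Hence $P(\mathbf{a})$ and $P(T)\boldsymbol\Psi$ are both nonzero at all but finitely many $\kappa$. For each such $\kappa$, the form \eqref{eq:special} has a nonzero component in $\pi_{\chi\lambda_\kappa}\otimes\rho_\kappa$. Since $g_1\otimes\rho_\kappa$ lies in $\pi_1\otimes\rho_\kappa$, Theorem~\ref{thm:HK} gives $L(\chi\lambda_\kappa)\neq0$.
\end{proof}

\end{document}
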